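\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Sl}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[$C^1$ entropy formula without domination]
{Ledrappier--Young entropy formula for $C^1$ diffeomorphisms
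without dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Ledrappier--Young entropy formula holds for an
ergodic measure of a $C^1$ diffeomorphism as soon as the local unstable
manifolds that appear in it exist. We assume no domination, no modulus
of continuity of the derivative, and no control of the size or the
holonomies of the leaves. The formula follows from a relation between
entropy, exponents and dimension that holds for every ergodic measure
of every $C^1$ diffeomorphism.

As applications, we obtain asymptotic product structure for hyperbolic
measures that have either stable or unstable manifolds, and exact
dimensionality of all ergodic hyperbolic measures of $C^1$
diffeomorphisms that preserve a complete flag of foliations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

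\subsection{Introduction}

The entropy of an invariant measure is produced in the expanding
directions, and the contribution of each direction depends on how the
measure is spread along it. Ruelle's inequality \cite{Ruelle78} gives
the largest possible contribution. Young \cite{Young} found the exact
relation on surfaces. For $C^2$ diffeomorphisms in any dimension,
Ledrappier and Young \cite{LY1,LY2} proved that
$h_m(f)=\sum_{\lambda_i>0}\lambda_i\gamma_i$, where the $\gamma_i$ are
the increments of the dimension of $m$ along the flag of unstable
manifolds. Brown \cite{Brown} extended this to class $C^{1+\beta}$. In
that class, Barreira, Pesin, and Schmeling \cite{BPS} proved that
hyperbolic measures are exact dimensional.

Regularity enters these proofs twice. It produces the unstable
manifolds, and it provides the charts and holonomy estimates in which
conditional measures are compared. In class $C^1$ the manifolds can
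fail to exist, as shown by Pugh \cite{Pugh} and by Bonatti, Crovisier,
and Shinohara \cite{BCS}. A dominated splitting restores them
\cite[Section~8]{ABC}, and it also yields fake foliations with H\"older
holonomies. On this basis Gan, Tong, and Yang \cite{GTY} and Tong
\cite{Tong2} proved entropy formulas under restrictions on
multiplicities. Tong \cite{Tong3} then removed these restrictions. The
main theorem of \cite{Tong3} gives the transverse formula at an
exponent $\lambda_i$ when both spectral gaps adjacent to $\lambda_i$
are dominated.

We show that the second use of regularity is unnecessary. Once the
local unstable manifolds exist at almost every point, the formulas
hold. The $C^{1+\beta}$ theory and the dominated $C^1$ theory thus
become two cases of one theorem, and each enters only through its
invariant manifold theorem. What the proof uses is an inequality
between the distances of two orbits at three times. This inequality
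follows from the existence of the leaves, and it can be checked
directly for classes of maps that are neither $C^{1+\beta}$ nor
dominated. We also prove a form of the formula that requires no
hypothesis at all.

The main new estimate, Theorem~\ref{thm:key}, concerns the information
in the itinerary of a point that is known to lie in a small cube. For
suitable lengths of the itinerary, this information is asymptotically
unchanged if the strong unstable leaf of the point is also known. The
proof refines the cube and extends the itinerary simultaneously. It
uses no transverse coordinate and no holonomy.

\subsection{Entropy formulas}

Throughout, $M$ is a closed Riemannian manifold, $f\in\Diff^1(M)$, and
$m$ is an ergodic invariant probability measure. Let
$\lambda_1>\dots>\lambda_\nu$ be all its Lyapunov exponents, with
Oseledets bundles $E^k$ of dimensions $d_k$, and let $u$ be the number
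of positive ones. Put $\lambda_0=\infty$, $\lambda_{\nu+1}=-\infty$,
$z^\pm=\max\{\pm z,0\}$, and
\[
 E^{(j)}=\bigoplus_{k\le j}E^k,\qquad
 E^{\widehat{(j)}}=\bigoplus_{k>j}E^k .
\]
When two points $x,y$ are under discussion we write
$r_k=d(f^kx,f^ky)$. For $0\le j\le u$ and $a,R>0$, the global and
local unstable sets are
\begin{align*}
 W^j(x)&=\{y:\textstyle\limsup_{n\to\infty}\frac1n\log r_{-n}\le-\lambda_j\},\\
 W_{a,R}(x)&=\{y:r_{-n}\le Re^{-an}\text{ for all }n\ge0\}.
\end{align*}

\begin{definition}\label{def:exist}
\emph{Unstable manifolds exist at level $j\le u$} if there are
$a\in(\lambda_{j+1}^+,\lambda_j)$ and a measurable function $R>0$ such
that, for almost every $x$, the set $W_{a,R(x)}(x)$ agrees in some
neighborhood of $x$ with a $C^1$ submanifold tangent at $x$ to
$E^{(j)}(x)$.
\end{definition}

This is the qualitative conclusion of the local unstable manifold
theorem. It holds at all levels if $f$ is $C^{1+\beta}$
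\cite{Pesin,Ruelle79}. It holds at level $j$ if
$E^{(j)}\oplus E^{\widehat{(j)}}$ is dominated on the support of $m$;
see Section~\ref{sec:manifolds}. We use it only through the next
property. A positive measurable function $C$ is \emph{tempered} if
$\frac1n\log C(f^nx)\to0$ almost everywhere as $n\to\pm\infty$. We say
that $y$ is \emph{$C$-close} to $x$ on an interval of times if
$r_k\le1/C(f^kx)$ for all $k$ in that interval.

\begin{definition}\label{def:sep}
A level $j\in\{0,\dots,\nu\}$ is \emph{separated} if for all
$\lambda_{j+1}<b<c<\lambda_j$ there is a tempered $C\ge1$ such that
\begin{equation}\label{eq:three}
 r_0\le C(x)\max\{e^{bp}r_{-p},\ e^{-cq}r_q\}
\end{equation}
for almost every $x$, all integers $p,q\ge0$, and all $y$ that are
$C$-close to $x$ on $[-p,q]$.
\end{definition}

This property of a spectral gap is the same for $f$ and $f^{-1}$. We
show in Section~\ref{sec:geometry} that a level at which unstable
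manifolds exist is separated, and that the levels $0$ and $\nu$ are
always separated.

Let $j\le u$ be separated. Fix $a\in(\lambda_{j+1}^+,\lambda_j)$ and
put $B^j(x,r)=W_{a,r}(x)$. A measurable partition $\xi$ is
\emph{subordinate} to $W^j$ if for almost every $x$ there is $r>0$
with $B^j(x,r)\subset\xi(x)\subset W^j(x)$. Increasing subordinate
partitions exist. For such a partition, with conditional measures
$m^j_x$, set
\[
 h_j=H(f^{-1}\xi\mid\xi),\qquad
 \delta_j(x,r)=\frac{\log m^j_x(B^j(x,r))}{\log r}.
\]
Let $\underline\delta_j$ and $\overline\delta_j$ be the lower and upper
limits of $\delta_j(x,r)$ as $r\to0$. By Lemma~\ref{lem:xi}, the
choices do not affect $h_j$ and change $\delta_j(x,r)$ only by $o(1)$.
When unstable manifolds exist, one may equally use their intrinsic
balls, so these are the usual partial entropies and dimensions. They
vanish for $j=0$.

\begin{theorem}\label{thm:main}
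Let $1\le i\le u$. Suppose that unstable manifolds exist at the levels
$i-1$ and $i$, or only that these levels are separated. Then, for
almost every $x$,
\[
 \lim_{r\to0}\bigl(\delta_i(x,r)-\delta_{i-1}(x,r)\bigr)
 =\frac{h_i-h_{i-1}}{\lambda_i}\in[0,d_i].
\]
In particular, $\underline\delta_i-\underline\delta_{i-1}$ and
$\overline\delta_i-\overline\delta_{i-1}$ both equal this number.
\end{theorem}

The last assertion is \cite[Theorem~1.1]{Tong3} when
$E^{(i-1)}\oplus E^i\oplus E^{\widehat{(i)}}$ is dominated. The next
two theorems remove domination from
\cite[Theorems~1.2 and~1.3]{Tong3}.

\begin{theorem}\label{thm:unstable}
If a level $j\le u$ is separated, then
\[
 0\le h_m(f)-h_j\le\sum_{k>j}d_k\lambda_k^+ .
\]
In particular, $h_m(f)=h_u$ whenever unstable manifolds exist at
level $u$.
\end{theorem}

\begin{theorem}\label{thm:full}
Suppose that unstable manifolds exist at the levels $1,\dots,u$, or
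only that these levels are separated. Then each $\delta_j(x,r)$
converges almost everywhere to a constant $\delta_j$. The increments
$\gamma_j=\delta_j-\delta_{j-1}$ satisfy
\[
 0\le\gamma_j\le d_j,\qquad h_j=\sum_{k\le j}\lambda_k\gamma_k,\qquad
 h_m(f)=\sum_{k\le u}\lambda_k\gamma_k .
\]
\end{theorem}

All three are consequences of the following theorem, which has no
hypothesis on $f$ or $m$. Put $\delta(x,r)=\log m(B(x,r))/\log r$.

\begin{theorem}\label{thm:general}
Let $m$ be any ergodic measure of any $f\in\Diff^1(M)$. For almost
every $x$ and every sequence of radii tending to zero, there are a
subsequence and numbers $\gamma_k\in[0,d_k]$, $1\le k\le\nu$, with the
following properties. The limits are taken along the subsequence.
\begin{enumerate}
\item $\delta(x,r)\to\sum_k\gamma_k$.
\item $h_m(f)\le\sum_k\lambda_k^+\gamma_k=\sum_k\lambda_k^-\gamma_k$.
\item At every separated level $j\le u$,
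\[
 \delta_j(x,r)\to\sum_{k\le j}\gamma_k,\qquad
 h_j=\sum_{k\le j}\lambda_k\gamma_k .
\]
\item Assertion \textup{(3)} also holds for $f^{-1}$, with the same
number $\gamma_k$ attached to each bundle $E^k$.
\end{enumerate}
\end{theorem}

Without separated levels we claim neither equality in (2) nor that the
$\gamma_k$ are independent of the point and the subsequence. We also do
not claim that separation is necessary for the formulas.

\subsection{Measure dimension}

Let $E^c$ be the bundle of the zero exponent. Write $m^u_x,B^u$ for the
objects at level $u$, and $m^s_x,B^s$ for the corresponding objects of
$f^{-1}$.

\begin{theorem}[Asymptotic product structure]\label{thm:product}
Suppose that level $u$ and the corresponding level of $f^{-1}$ are
separated. Then, for almost every $x$, every $\eps>0$, and all small
$r$,
\[
 r^{\dim E^c+\eps}\le
 \frac{m(B(x,r))}{m^u_x(B^u(x,r))\,m^s_x(B^s(x,r))}\le r^{-\eps}.
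\]
If all levels are separated, and $d^u,d^s$ are the dimensions of
$m^u_x,m^s_x$, then
\[
 d^u+d^s\le\liminf_{r\to0}\delta(x,r)\le\limsup_{r\to0}\delta(x,r)
 \le d^u+d^s+\dim E^c .
\]
If moreover $m$ is hyperbolic, it is exact dimensional.
\end{theorem}

This contains \cite[Theorems~1.5 and~1.6]{Tong3} and the exact
dimensionality theorem of \cite{BPS} for ergodic measures. For a
hyperbolic measure the two levels in the first assertion describe the
same gap. It is then enough that \emph{either} the stable \emph{or} the
unstable manifolds exist. On a surface with $\lambda_1>0>\lambda_2$,
either family alone gives Young's formula
$\dim m=h_m(f)(1/\lambda_1-1/\lambda_2)$.

\subsection{Invariant foliations}

By a foliation we mean a continuous foliation whose leaves are $C^1$
and tangent to a continuous plane field.

\begin{corollary}\label{cor:flag}
Suppose that $f\in\Diff^1(M)$ preserves foliations
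$\mathcal F^1,\dots,\mathcal F^{\dim M-1}$, where $\mathcal F^l$ has
dimension $l$ and subfoliates the next one. Then all levels of all
ergodic measures are separated. Hence every ergodic measure satisfies
the conclusions of Theorem~\ref{thm:full}, and every ergodic hyperbolic
measure is exact dimensional.
\end{corollary}

The order of the foliations need not be related to the order of the
exponents. The corollary covers every $C^1$ surface diffeomorphism that
preserves a foliation. It also covers every $C^1$ skew product with
circle fibers over an Anosov diffeomorphism of $\mathbb T^2$: take the
fibers, and the preimages of the unstable leaves of the base. Such a
map has no dominated splitting if, for example, the fiber exponent
equals the unstable exponent of the base at one periodic orbit and the
stable exponent at another.

\subsection{Related work}

Upper bounds for dimension in terms of the Lyapunov spectrum go back to
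Ledrappier \cite{Led}. For expanding and contracting $C^1$ systems, see
Huang and Zhang \cite{HZ} and Feng and Simon \cite{FS}. Feng and Hu
\cite{FH} proved exact dimensionality for products of conformal $C^1$
iterated function systems. In class $C^{1+\beta}$, a lower bound for
the pointwise dimension that allows zero exponents was proved by
Ben Ovadia and Rodriguez-Hertz \cite{BOHR}.

Pesin's entropy formula has recently been obtained without domination
in two other settings. Bai, Lin, and Tian \cite{BLT} treat attractors
with a continuous splitting and averaged hyperbolicity. Bru\'e,
Colombo, and Johansson \cite{BCJ} treat measures comparable to volume
under a Lusin-type H\"older condition on the derivative. Those results
concern special measures, whereas the measures here are arbitrary.

\subsection{Outline of the proof}

Section~\ref{sec:geometry} derives \eqref{eq:three} by following the
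distance from an orbit to an invariant plaque. The method of estimating
along long blocks of time is that of \cite[Section~8]{ABC}.
Section~\ref{sec:partitions} constructs partitions $\D_t$ into cubes of
size $e^{-t}$, subordinate partitions $\xi_j$, and a partition $\PP$ in
the manner of Ma\~n\'e \cite{Mane}.

Consider the information of the $\PP$-itinerary of length $n$, given
$\D_t$. If $t/n$ is a fixed number in the gap at a separated level $j$,
Sections~\ref{sec:lower} and~\ref{sec:upper} show that it equals
$nh_j-t\,\delta_j(x,e^{-t})+o(t)$. The transverse formula says that the
expressions for $j=i-1$ and $j=i$ agree at $n=t/\lambda_i$. Covering
estimates connect the expressions for different gaps, and
Section~\ref{sec:formulas} turns the resulting inequalities into the
numbers $\gamma_k$ by convex duality.

We bound information by assigning weights to successive refinements.
This is the comparison mechanism of Tong \cite[Section~5.2]{Tong3}; the
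underlying inequality is known in information theory as Barron's lemma
\cite[Section~II.1]{Shields}. Working one scale at a time, where leaves
look like parallel planes, follows the local entropy averages of
Hochman and Shmerkin \cite{HS}.

\section{Geometric preliminaries}\label{sec:geometry}

If $m$ has an atom, all entropies and dimensions vanish and the
theorems hold with $\gamma_k=0$. We therefore assume that $m$ has no
atoms; Proposition~\ref{prop:flag} does not use this assumption. Embed
$M$ isometrically in some $\R^{n_0}$, and let $L\ge3$ be a Lipschitz
constant of $f^{\pm1}$. Measurability refers to the completion of $m$,
which covers the sets defined below by quantifying over points or over
$C^1$ graphs.

We use two standard facts. First, $C$ is tempered if $\log C\in L^1$,
or if $(C\circ f^N)/C$ is bounded above for some $N\ge1$. In the latter
case $\frac1n\log C(f^{nN}x)$ converges by Birkhoff's theorem, and the
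limit is zero by recurrence. Second, a tempered $C$ is bounded above by
the tempered function $C'=\sup_{n\in\mathbb Z}e^{-\eps|n|}C\circ f^n$.
This function is \emph{$\eps$-slow}, meaning that
$C'\circ f^{\pm1}\le e^\eps C'$. In Definition~\ref{def:sep}, $C$ can
always be enlarged.

\begin{lemma}[Block averages]\label{lem:block}
Let $(\phi_n)$ be a subadditive sequence of measurable functions with
$|\phi_n|\le C_0n$ and $\phi_n/n\to\chi$ almost everywhere. Let
$\eps,C_1>0$. There are $N\ge1$ and $\eta>0$ such that, if
$m(K)>1-\eta$ and
\[
 g=\phi_N+C_1\ \text{ on }K,\qquad g=C_1N\ \text{ off }K,
\]
then the Birkhoff averages of $g$ under $f^{\pm N}$ converge almost
everywhere to a limit smaller than $N(\chi+\eps)$.
\end{lemma}
\begin{proof}
Choose $N_0$ with $\int\phi_{N_0}\,dm<N_0(\chi+\eps/2)$. Cut $[0,N)$
into blocks of length $N_0$ in each of the $N_0$ possible ways and
average. Subadditivity gives
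$\phi_N\le N_0^{-1}\sum_{k<N}\phi_{N_0}\circ f^k+3C_0N_0$. Also,
almost every $f^N$-orbit visits $M\setminus K$ with frequency at most
$N\eta$. The limit is therefore at most
\[
 N(\chi+\eps/2)+3C_0N_0+C_1+(C_0+C_1)N^2\eta .
\]
Take $N$ large and then $\eta$ small.
\end{proof}

\subsection{Plaque families and their growth estimates}

\begin{definition}
A \emph{plaque family} is a measurable family of compact sets
$D(x)\ni x$, defined almost everywhere, such that $D(x)$ agrees near
$x$ with a $C^1$ submanifold and, for some tempered $\rho$,
\[
 f(D(x))\cap B(fx,\rho(x))=D(fx)\cap B(fx,\rho(x)).
\]
A \emph{flag} is a sequence of plaque families $D^0,\dots,D^\ell$ of
increasing dimensions, with $D^0(x)=\{x\}$, $D^\ell(x)=M$, and
$D^{l-1}(x)\subset D^l(x)$ near $x$.
\end{definition}

The spaces $F^l(x)=T_xD^l(x)$ form invariant bundles. A flag for $f$ is
also a flag for $f^{-1}$.

\begin{proposition}\label{prop:flag}
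Suppose that there is a flag such that, for each $l$, the exponents on
$F^l/F^{l-1}$ are either all at most $\lambda_{j+1}$ or all at least
$\lambda_j$. Then level $j$ is separated.
\end{proposition}
\begin{proof}
Call $l$ slow in the first case and fast in the second. Put
\[
 \sigma_l(k)=d\bigl(f^ky,D^{l-1}(f^kx)\bigr),\qquad 1\le l\le\ell+1 .
\]
Then $\sigma_l(k)\le\sigma_1(k)=r_k$ and $\sigma_{\ell+1}=0$. A point
of $D^{l-1}(f^kx)$ nearest to $f^ky$ lies within $2r_k$ of $f^kx$. Let
$\rho$ be a common tempered radius for the flag. Local invariance gives
\begin{equation}\label{eq:onestep}
 L^{-1}\sigma_l(k)\le\sigma_l(k+1)\le L\sigma_l(k)
 \qquad\text{if }3Lr_k\le\rho(f^kx).
\end{equation}

\emph{Step 1: one block.} Let $\phi_n(x)$ be the logarithm of the norm
of $Df^n_x$ on $F^l/F^{l-1}$. We claim that for fixed $N$, almost every
$x$, and all $y$ near enough to $x$,
\begin{equation}\label{eq:goodstep}
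 \sigma_l(N)\le3e^{\phi_N(x)}\sigma_l(0)+L^N\sigma_{l+1}(0).
\end{equation}
Let $z\in D^l(x)$ and $w\in D^{l-1}(x)$ be nearest to $y$. For $y$ near
$x$, both lie in $D^l(x)$, and $d(z,w)\le2\sigma_l(0)$. Since $D^l(x)$
and $f^N$ are $C^1$, there is $v\in F^l(x)$ with
\[
 z-w=v+o(|z-w|),\qquad f^Nz-f^Nw=Df^N_xv+o(|z-w|)
\]
as $y\to x$. Write $Df^N_xv=v_1+v_2$, where $v_1\in F^{l-1}(f^Nx)$ and
$|v_2|\le e^{\phi_N(x)}|v|$. The plaque $D^{l-1}(f^Nx)$ contains $f^Nw$
and is $C^1$ near $f^Nx$, so it passes within $o(|v_1|)$ of $f^Nw+v_1$.
Its distance to $f^Nz$ is thus at most $(e^{\phi_N(x)}+o(1))d(z,w)$.
Since $d(f^Ny,f^Nz)\le L^N\sigma_{l+1}(0)$, the claim follows.

\emph{Step 2: iteration.} Let $l$ be slow and $b>\lambda_{j+1}$. Apply
Lemma~\ref{lem:block} with $\chi+\eps=b$ and $C_1=\log L$. Choose
$r_*>0$ and $K$, with $m(K)>1-\eta$, so that \eqref{eq:goodstep} holds
for $x\in K$ and $r_0\le r_*$. Off $K$ we use \eqref{eq:onestep}. Thus
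\[
 \sigma_l(k+N)\le e^{g(f^kx)}\sigma_l(k)+L^N\sigma_{l+1}(k)
\]
whenever $y$ is $\max\{1/r_*,3L/\rho\}$-close to $x$ on $[k,k+N]$. The
function
\[
 A_0(x)=\sup_{i\ge0}\exp\Bigl(\sum_{k=1}^ig(f^{-kN}x)-biN\Bigr)
\]
is finite almost everywhere. It is tempered because
$A_0\circ f^N=\max\{1,e^{g-bN}A_0\}$. Iterate the recursion from time
$-N\lfloor p/N\rfloor$, at which $\sigma_l\le L^Nr_{-p}$. We obtain a
tempered $A$ such that
\begin{equation}\label{eq:slow}
 \sigma_l(0)\le A(x)\Bigl(e^{bp}r_{-p}
   +\sum_{i=0}^pe^{bi}\sigma_{l+1}(-i)\Bigr)
\end{equation}
if $y$ is $A$-close to $x$ on $[-p,0]$. If $l$ is fast and
$c<\lambda_j$, the same argument for $f^{-1}$ gives
\begin{equation}\label{eq:fast}
 \sigma_l(0)\le A(x)\Bigl(e^{-cq}r_q
   +\sum_{i=0}^qe^{-ci}\sigma_{l+1}(i)\Bigr)
\end{equation}
if $y$ is $A$-close to $x$ on $[0,q]$.

\emph{Step 3: descending induction on $l$.} We show that for all
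$\lambda_{j+1}<b<c<\lambda_j$ there is a tempered $C$ with
\[
 \sigma_l(0)\le C(x)\bigl(e^{bp}r_{-p}+e^{-cq}r_q\bigr)
\]
if $y$ is $C$-close to $x$ on $[-p,q]$. This is trivial for $l=\ell+1$.
Assume it for $l+1$, and let $l$ be slow. Take $\eps>0$ with
$b-\eps>\lambda_{j+1}$. Use \eqref{eq:slow} with $b-\eps$, and use the
induction hypothesis at $f^{-i}x$ with $(b-\eps,c)$ and an $\eps$-slow
$C$. The sum in \eqref{eq:slow} is at most
\[
 C(x)\sum_{i=0}^pe^{bi}
 \bigl(e^{(b-\eps)(p-i)}r_{-p}+e^{-c(q+i)}r_q\bigr)
 \le\mathrm{const}\cdot C(x)\bigl(e^{bp}r_{-p}+e^{-cq}r_q\bigr).
\]
This proves the assertion for $l$. The fast case is symmetric, and
$l=1$ gives \eqref{eq:three}.
\end{proof}

The flag $\{x\}\subset M$ shows that the levels $0$ and $\nu$ are
separated. A flag $\{x\}\subset D(x)\subset M$ shows that level $j$ is
separated if either $E^{(j)}$ or $E^{\widehat{(j)}}$ is tangent to a
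plaque family.

\subsection{Local unstable manifolds}\label{sec:manifolds}

\begin{proposition}\label{prop:exist}
Let $1\le j\le u$. Unstable manifolds exist at level $j$ if and only if
$E^{(j)}$ is tangent to a plaque family $D$. In that case level $j$ is
separated. Moreover, for every $a\in(\lambda_{j+1}^+,\lambda_j)$ and
almost every $x$ there is $C_x$ such that, for all small $r$,
\begin{equation}\label{eq:balls}
 D(x)\cap B(x,r/C_x)\subset W_{a,r}(x)\subset D(x)\cap\overline B(x,r).
\end{equation}
\end{proposition}
\begin{proof}
Let $a,R$ be as in Definition~\ref{def:exist}. There are constants
$0<r\le R_0$ and a set $K$ of positive measure with the following
properties. For $x\in K$ we have $R_0\le R(x)\le2R_0$, and the compact
set $\Delta(x)=W_{a,R(x)}(x)\cap\overline B(x,r)$ meets each open ball
$B(x,r')$, $r'\le r$, in a connected $C^1$ submanifold of dimension
$\dim E^{(j)}$. Since $m$ has no atoms, we may shrink $K$ so that its
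first return time $\tau=\tau(x)$ satisfies $2R_0e^{-a\tau}\le r$. Then
\[
 f^{-\tau}\Delta(f^\tau x)\subset W_{a,r}(x)\subset\Delta(x),
 \qquad x\in K.
\]
Consider the connected manifold $\Delta(x)\cap B(x,rL^{-\tau})$. Its
intersection with $f^{-\tau}\Delta(f^\tau x)$ is closed in it and
contains $x$. This intersection is also open in it, by invariance of
domain, because $f^\tau B(x,rL^{-\tau})\subset B(f^\tau x,r)$. So it is
the whole manifold. Hence $f^\tau\Delta(x)$ and $\Delta(f^\tau x)$
agree in $B(f^\tau x,rL^{-2\tau})$.

Define $D(f^kx)=f^k\Delta(x)$ for $x\in K$ and $0\le k<\tau(x)$. Local
invariance holds with $\rho=rL^{-2\tau(x)}$ at $f^{\tau(x)-1}x$ and
$\rho=1$ elsewhere. By Kac's formula $\log\rho\in L^1$, so $D$ is a
plaque family.

Conversely, let $D$ be a plaque family tangent to $E^{(j)}$, with $D=M$
if $E^{(j)}=TM$. Apply Proposition~\ref{prop:flag} and its proof to
$\{x\}\subset D(x)\subset M$, with $b<a<c$ and $A\ge3L/\rho$. For small
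$r$, every $y\in W_{a,r}(x)$ is $A$-close to $x$ on $(-\infty,0]$. By
\eqref{eq:slow}, $d(y,D(x))\le A(x)e^{bp}r_{-p}\to0$ as $p\to\infty$.
This gives the second inclusion in \eqref{eq:balls}.

Now let $y\in D(x)$ be $A$-close to $x$ on $[-n,0]$. Then $\sigma_2=0$
on this interval by \eqref{eq:onestep}. So \eqref{eq:fast} at $f^{-n}x$
gives
\[
 r_{-n}\le A(f^{-n}x)e^{-cn}r_0\le C_xe^{-an}r_0 .
\]
If $r_0$ is below a threshold depending only on $x$, it follows that
$r_{-n-1}\le Lr_{-n}\le1/A(f^{-n-1}x)$. By induction the estimate holds
for all $n$, which is the first inclusion. Finally, \eqref{eq:balls}
implies the property in Definition~\ref{def:exist}.
\end{proof}

Each bundle of a dominated splitting is tangent to a plaque family of
uniform size \cite[Theorem~5.5]{HPS}. So domination of
$E^{(j)}\oplus E^{\widehat{(j)}}$ implies that unstable manifolds exist
at level $j$. By \eqref{eq:balls}, the sets $W_{a,r}(x)$ are comparable
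to intrinsic balls whenever unstable manifolds exist.

\begin{lemma}\label{lem:leaf}
Let $j\le u$ be separated and $a,c\in(\lambda_{j+1}^+,\lambda_j)$. For
almost every $x$ and every $R$ there is $C_{x,R}$ such that
\[
 r_{-n}\le C_{x,R}\,e^{-cn}r_0\qquad(y\in W_{a,R}(x),\ n\ge0).
\]
\end{lemma}
\begin{proof}
Use Definition~\ref{def:sep} with $(b,c')$, where $b<a$ and
$c'>\max\{a,c\}$. There is $n_1$ such that all $y\in W_{a,R}(x)$ are
$C$-close to $x$ on $(-\infty,-n_1]$. For $n\ge n_1$, apply
\eqref{eq:three} at $f^{-n}x$ with $q=n-n_1$ and let $p\to\infty$. This
gives $r_{-n}\le C(f^{-n}x)e^{-c'(n-n_1)}r_{-n_1}$. Now use that $C$ is
tempered and that $r_{-n}\le L^nr_0$ for $n\le n_1$.
\end{proof}

It follows that $W^j(x)=\bigcup_RW_{a,R}(x)$, and that changing $a$
changes the small balls $B^j(x,r)$ only by a bounded factor in the
radius. They are the balls of the metric
$\sup_{n\ge0}e^{an}d(f^{-n}y,f^{-n}z)$ on $W^j(x)$. This metric is
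separable, since the sets $W_{c,R}(x)$ with $c>a$ are compact for it.

\section{Partitions and conditional information}\label{sec:partitions}

We use the theory of measurable partitions as in \cite{Rokhlin}. We
write $\U\prec\V$ if $\V$ refines $\U$, and
$I(\U\mid\V)(x)=-\log m^\V_x(\U(x))$. The chain rule reads
$I(\U\vee\V\mid\W)=I(\V\mid\W)+I(\U\mid\V\vee\W)$. For functions
depending on an integer $t\to\infty$, we write $X_t\lesssim Y_t$ if
$\limsup(X_t-Y_t)/t\le0$ almost everywhere. We write $X_t\approx Y_t$
if also $Y_t\lesssim X_t$.

\subsection{Comparison of information}

A measurable function $\psi:G\to\R$ is a \emph{cost on $G$ for adding
$\U$ to $\A$} if
\[
 \sum_{U\in\U}\ \sup_{A\cap U\cap G}e^{-\psi}\le1
 \qquad\text{for every }A\in\A,
\]
where $\sup\emptyset=0$. When $G$ is not mentioned, it has full
measure. A cost remains a cost if $\A$ is refined. There are two basic
examples:
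\begin{itemize}
\item $\psi=I(\U\mid\C)$, if $\C\prec\A$ and this function is finite
almost everywhere;
\item any $\psi$ such that, for each $x\in G$, the atom $\A(x)$ meets
at most $e^{\psi(x)}$ atoms of $\U$.
\end{itemize}
The next lemma is a form of \cite[Lemma~5.2]{Tong3}.

\begin{lemma}\label{lem:cost}
If $\U_1,\dots,\U_n$ are added successively to $\A$, with costs
$\psi_1,\dots,\psi_n$ on $G$, then for every $\theta>0$
\[
 m\Bigl\{x\in G:I(\U_1\vee\dots\vee\U_n\mid\A)>\sum_k\psi_k+\theta\Bigr\}
 \le e^{-\theta}.
\]
\end{lemma}
\begin{proof}
Give each atom $B$ of $\A\vee\U_1\vee\dots\vee\U_n$ the weight
$\sup_{B\cap G}\exp(-\sum_k\psi_k)$. By induction on $n$, the weights
inside an atom of $\A$ have sum at most one. If $B$ meets the set in
the statement, its conditional measure is less than $e^{-\theta}$ times
its weight. Sum over these $B$ and integrate.
\end{proof}

Suppose the partitions depend on $t$. Taking $\theta=2\log t$ and using
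the Borel--Cantelli lemma, we see that the information is $\lesssim$
the total cost, almost everywhere on $G$. In particular,
\begin{equation}\label{eq:mono}
 I(\U_t\mid\V_t\vee\W_t)\lesssim I(\U_t\mid\V_t)
\end{equation}
when the right side is finite. With the chain rule, this shows that if
$I(\W_t\mid\V_t)\approx0$, then
\begin{equation}\label{eq:negl}
 I(\U_t\mid\V_t\vee\W_t)\approx I(\U_t\vee\W_t\mid\V_t)
 \approx I(\U_t\mid\V_t).
\end{equation}

\subsection{Cubes and subordinate partitions}

For each separated $j\le u$, fix rational numbers
\[
 \lambda_{j+1}^+<b_j<a_j<c_j<\lambda_j ,
\]
and define $B^j$ using $a_j$. We make these choices, and all the
following ones, for $f^{-1}$ as well.

Take a translate of the dyadic grids of $\R^{n_0}$. For $s\ge0$, let
$\D_s$ be the partition of $M$ by cubes of one generation, with side
comparable to $e^{-s}$. We arrange that its atoms have diameter at most
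$e^{-s}$ and that $\D_s\prec\D_{s'}$ for $s\le s'$. Fix $b>0$. For a
random translation, the expected measure of
$\{x:B(x,n^{-2}e^{-bn})\not\subset\D_{bn}(x)\}$ is $O(n^{-2})$. We can
therefore choose the translation so that the grid boundaries are null
and
\begin{equation}\label{eq:grid}
 \sum_{n\ge1}m\{x:B(x,n^{-2}e^{-bn})\not\subset\D_{bn}(x)\}<\infty
\end{equation}
for $b=1$ and for all the $b_j$. Define
\[
 \xi_j=\bigvee_{n\ge0}f^n\D_{b_jn}.
\]
Then $f\xi_j\prec\xi_j$, and $f^{-n}\xi_j\succ\D_{b_jn}$ increases to
the partition into points. Also $\xi_j\prec\xi_i$ for $i<j$.

\begin{lemma}\label{lem:xi}
There is a tempered $\rho_j\le1$ such that, almost everywhere,
\[
 B^j(x,\rho_j(x))\subset\xi_j(x)\subset W_{b_j,1}(x).
\]
All increasing subordinate partitions give the same number $h_j$, and
$h_j\le h_m(f)$. For each of them,
\begin{equation}\label{eq:cubeball}
 -\log m^j_x(B^j(x,e^{-t}))\approx I(\D_t\mid\xi_j),\qquad
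 -\log m(B(x,e^{-t}))\approx I(\D_t).
\end{equation}
This remains true if the radii are multiplied by a factor depending on
$x$.
\end{lemma}
\begin{proof}
Omit the index $j$. The inclusions hold with
\[
 \rho(x)=\tfrac12\inf_{n\ge0}e^{an}
 \min\bigl\{1,d\bigl(f^{-n}x,M\setminus\D_{bn}(f^{-n}x)\bigr)\bigr\}.
\]
This function is positive almost everywhere by \eqref{eq:grid}, since
$a>b$. It is tempered because $\rho\circ f\le e^a\rho$. So $\xi$ is
subordinate. If $\U\prec f^{-1}\xi$ is finite, then
$H(\U\mid\xi)\le H(\U\mid\bigvee_{n\ge1}f^n\U)\le h_m(f)$. Hence
$H(f^{-1}\xi\mid\xi)\le h_m(f)$.

Let $\xi'$ be another increasing subordinate partition, and put
$\zeta=\xi\vee\xi'$. Distinct atoms of $\zeta$ through typical points
of one leaf contain disjoint balls. By separability there are countably
many of them. Thus $\varphi=I(\zeta\mid\xi)$ is finite almost
everywhere, and $m^\zeta_x$ is the normalized restriction of $m^\xi_x$
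to $\zeta(x)$. Expanding $I(f^{-1}\zeta\mid\xi)$ in two ways gives
\[
 I(f^{-1}\zeta\mid\zeta)+\varphi=I(f^{-1}\xi\mid\xi)+\varphi\circ f .
\]
By Birkhoff's theorem and recurrence, $\zeta$ and $\xi$ have the same
entropy. The same holds for $\zeta$ and $\xi'$. Moreover $m^\xi_x$ and
$m^{\xi'}_x$ are proportional on a ball $B^j(x,r)$.

It remains to prove \eqref{eq:cubeball} for $\xi$. Put
$t_\pm=t\pm\lceil\sqrt t\,\rceil$. By Lemma~\ref{lem:leaf} and
\eqref{eq:grid}, for almost every $x$, every $C>0$, and all large $t$,
\[
 \xi(x)\cap\D_{t_+}(x)\subset B^j(x,Ce^{-t})\subset\D_{t_-}(x).
\]
Adding $\D_{t_+}$ to $\D_{t_-}$ costs $O(\sqrt t)$, which gives the
first relation. The second is proved in the same way.
\end{proof}

\subsection{The adapted partition}

For a partition $\PP$ and real numbers $p<q$, put
$\PP_p^q=\bigvee_{p\le k<q}f^{-k}\PP$. We call $f^{-k}\PP$ the
\emph{symbol at time $k$}. Let $C_j$ be a $(c_j-a_j)$-slow tempered
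function for which \eqref{eq:three} holds with $(b_j,c_j)$. Choose a
measurable $\omega>0$ with $\omega\circ f^{\pm1}\ge\omega/2$ and
$\omega\le\rho_j/C_j$ at all the separated levels considered, for both
$f$ and $f^{-1}$.

\begin{lemma}\label{lem:mane}
There are a countable generator $\PP$ of finite entropy and a set $E$
of positive measure with the following property. If $k<q$ are integers,
$f^kx\in E$, and $y\in\PP_k^q(x)$, then $r_n\le\omega(f^nx)$ for
$k\le n\le q$. The same holds for $f^{-1}$.
\end{lemma}
\begin{proof}
Take $\omega_0\in(0,1)$ such that $E=\{\omega\ge\omega_0\}$ has
positive measure, and let $\tau$ be the first return time to $E$. Keep
$M\setminus E$ as an atom, and cut each set $\{x\in E:\tau(x)=n\}$ by
$\D_s$, where $e^{-s}=\omega_0(2L)^{-n}$. This uses $e^{O(n)}$ cubes.
Since $\tau$ is integrable, the resulting partition has finite entropy.
If $x\in E$ and $y$ lie in the same atom, then
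$r_n\le\omega_02^{-n}\le\omega(f^nx)$ for $0\le n\le\tau(x)$. Applying
this at successive visits to $E$ gives the stated property. Finally,
join this partition with its analogue for $f^{-1}$ and with a generator
of finite entropy \cite[Section~10]{Rokhlin}.
\end{proof}

Any symbol can be added at the cost $I(\PP)\circ f^k$. Since $I(\PP)$
is integrable, boundedly many symbols at times $O(t)$ cost $o(t)$. By
\eqref{eq:negl}, we may therefore change the endpoints of an itinerary,
or the index of $\D_t$, by a bounded amount.

From here to the end of Section~\ref{sec:upper}, we fix a separated
level $j\le u$ and write $\xi,\rho,C,a,b,c$ without the index.

\begin{lemma}\label{lem:names}
Let $\tau>0$ and $n=\lceil\tau t\rceil$. Then
\begin{gather}
 I(\PP_{-n}^0\mid\xi)\approx I(\PP_0^n\mid f^{-n}\xi)
 \approx I(f^{-n}\xi\mid\xi\vee\PP_0^n)\approx0,\label{eq:zero}\\
 I(\PP_0^n\mid\xi)\approx nh_j,\qquad
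 H(\PP\mid\xi\vee\PP_{-\infty}^0)\le h_j.\label{eq:rate}
\end{gather}
\end{lemma}
\begin{proof}
Fix $l$. Given $f^{-n}\xi$, add each symbol at a time $k\le n-l$ at the
cost $I(\PP\mid f^{-l}\xi)\circ f^k$. By Birkhoff's theorem,
$I(\PP_0^n\mid f^{-n}\xi)\lesssim nH(\PP\mid f^{-l}\xi)$. The same
bound holds for $I(\PP_{-n}^0\mid\xi)$, and
$H(\PP\mid f^{-l}\xi)\to0$ as $l\to\infty$.

Next add $f^{-k-1}\xi$, $0\le k<n$, successively to $\xi\vee\PP_0^n$.
Use the cost $I(f^{-1}\xi\mid\xi\vee\PP_{-l}^l)\circ f^k$ when
$l\le k\le n-l$, and $I(f^{-1}\xi\mid\xi)\circ f^k$ otherwise. The mean
of the first cost tends to zero as $l\to\infty$, because $h_j<\infty$
and $\PP$ generates. This proves \eqref{eq:zero}. By the chain rule,
$I(\PP_0^n\mid\xi)\approx I(f^{-n}\xi\mid\xi)$. The latter is a
Birkhoff sum of a function with mean $h_j$.

Finally, since $f^k\xi\prec\xi$ for $k\ge0$,
\begin{align*}
 nH(\PP\mid\xi\vee\PP_{-\infty}^0)
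 &\le\sum_{k<n}H(\PP\mid f^k\xi\vee\PP_{-k}^0)=H(\PP_0^n\mid\xi)\\
 &\le(n+l)h_j+nH(\PP\mid f^{-l}\xi).
\end{align*}
Divide by $n$, and let $n\to\infty$ and then $l\to\infty$.
\end{proof}

\subsection{The shape of cells}

Consider a family of partitions $\C$, each with a scale $s$ such that
$\C\succ\D_s$. We call the family \emph{flat along a bundle $F$} if,
for almost every $x$ and every $\theta>0$, the atom $\C(x)$ lies within
$\theta e^{-s}$ of $x+F(x)$ whenever $s$ is large enough. A pair
$(l,s)$, with $l$ a positive integer and $s\ge0$, is \emph{admissible}
if $|s-al|\le\sqrt l$.

\begin{lemma}\label{lem:shape}\leavevmode
\begin{enumerate}
\item The family $\xi\vee\D_s$ is flat along $E^{(j)}$.
\item The family $\PP_0^l\vee\D_s$, with $(l,s)$ admissible, is flat
along $E^{\widehat{(j)}}$.
\item For almost every $x$, every $T$, and all admissible $(l,s)$ with
$l$ large enough, each $y\in(\PP_{-l}^0\vee f^l\D_s)(x)$ satisfies
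$r_{-n}\le\rho(x)e^{-an}$ for $0\le n\le T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2), take points $y$ in the atoms of $x$, with $s\to\infty$
and $e^s(y-x)\to v\in T_xM$. It suffices to show that $v$ lies in the
stated bundle. For each fixed $n\in\mathbb Z$ we have
$e^sr_n\to|Df^n_xv|$.

In case (1), Lemma~\ref{lem:leaf} gives
$|Df_x^{-n}v|\le C_{x,1}e^{-cn}$ for all $n\ge0$. Since
$c>\lambda_{j+1}$, this forces $v\in E^{(j)}(x)$.

In case (2), $y$ is $C$-close to $x$ on $[0,l]$ once $l$ is large.
Indeed, Lemma~\ref{lem:mane} applies from the first visit of $x$ to
$E$, and before that fixed time we use $r_0\to0$. By \eqref{eq:three}
at $f^nx$,
\[
 e^sr_n\le C(f^nx)\max\{e^{bn},e^{s-c(l-n)}\}.
\]
The second term tends to zero because $c>a$. Thus
$|Df^n_xv|\le C(f^nx)e^{bn}$ for all $n\ge0$. Since $b<\lambda_j$, this
forces $v\in E^{\widehat{(j)}}(x)$.

In case (3), the first visit of the orbit of $x$ to $E$ after time $-l$
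occurs at a time $-l+o(l)$, by Birkhoff's theorem. Until then
$r_k\le L^{o(l)}e^{-s}\le1/C(f^kx)$, because $C$ is tempered.
Afterwards Lemma~\ref{lem:mane} applies. So $y$ is $C$-close to $x$ on
$[-l,0]$, and $r_0\le\rho(x)/C(x)$. Since $C$ is $(c-a)$-slow,
\eqref{eq:three} at $f^{-n}x$ gives
\[
 r_{-n}\le\max\{C(f^{-n}x)e^{b(l-n)-s},\ \rho(x)e^{-an}\}.
\]
For $n\le T$ the first term tends to zero because $b<a$.
\end{proof}

\section{Lower bound for transverse entropy}\label{sec:lower}

We first bound the cost of following a flat cell along the orbit while
its scale changes at a constant rate $\kappa$.

\begin{lemma}[Cost of a cube]\label{lem:cube}
Let a family of partitions $\C$ be flat along a sum $F$ of Oseledets
bundles. Let $\kappa\in\R$, $\eps>0$, and
$\chi=\sum_{E^k\subset F}d_k(\lambda_k+\kappa)^+$. There are $N$ and a
bounded function $g$ with the following properties. The Birkhoff
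averages of $g$ under $f^{\pm N}$ have limits smaller than
$N(\chi+\eps)$ almost everywhere. For every $\C$ of sufficiently large
scale $s$, the function $g$ is a cost for adding
$f^{-N}\D_{s+\kappa N}$ to $\C$.
\end{lemma}
\begin{proof}
Let $\phi_n(x)$ be the sum of $(\kappa n+\log\sigma)^+$ over the
singular values $\sigma$ of $Df^n_x|_F$. This is the logarithm of the
norm of $e^{\kappa n}Df^n_x$ on the full exterior algebra of $F(x)$.
Hence $(\phi_n)$ is subadditive, and $\phi_n/n\to\chi$.

There is a constant $C_1$, independent of $N$ and $s$, with two
properties. First, $f^N\D_s(x)$ meets at most $e^{C_1N}$ atoms of
$\D_{s+\kappa N}$. Second, the $e^{-s-\kappa N}$-neighborhood of the
ellipsoid
\[
 f^Nx+Df^N_x\{v\in F(x):|v|\le e^{-s}\}
\]
meets at most $e^{\phi_N(x)+C_1}$ of them. Let $N,\eta$ be given by
Lemma~\ref{lem:block}. By flatness and differentiability of $f^N$, for
almost every $x$ the set $f^N\C(x)$ lies in this neighborhood once $s$
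is large. Choose $K$, with $m(K)>1-\eta$, on which the threshold for
$s$ is uniform. The function $g$ of Lemma~\ref{lem:block} is then a
cost of the second basic type.
\end{proof}

\begin{proposition}\label{prop:lower}
For every $\tau>0$,
\[
 0\lesssim I(\PP_0^{\tau t}\mid\D_t\vee\xi)
   -\bigl(\tau th_j-I(\D_t\mid\xi)\bigr)
 \lesssim t\sum_{k\le j}d_k(1-\tau\lambda_k)^+ .
\]
\end{proposition}
\begin{proof}
Put $n=\lceil\tau t\rceil$, and expand $I(\D_t\vee\PP_0^n\mid\xi)$ in
two ways. By Lemma~\ref{lem:names} and \eqref{eq:negl}, the middle
expression is
\[
 \approx I(\D_t\mid\xi\vee\PP_0^n)\approx I(\D_t\mid f^{-n}\xi)\ge0 .
\]
Apply Lemma~\ref{lem:cube} to $f^{-1}$, the family $\xi\vee\D_s$, and
$\kappa=1/\tau$. Here $\chi=\sum_{k\le j}d_k(1/\tau-\lambda_k)^+$. Put
$s_k=t-k/\tau$, and let $k$ run downwards through the multiples of $N$
in $[0,\tau t]$. Add the partitions $f^{-k}\D_{s_k}$ successively to
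$f^{-n}\xi$. The last one is $\D_t$.

After the step with index $k$, the current partition refines
$f^{-k}(\xi\vee\D_{s_k})$. So the next step costs $g\circ f^k$ if $s_k$
is large. The remaining steps are bounded in number and add partitions
of bounded cardinality. The total cost is therefore
$\lesssim\tau t(\chi+\eps)$. Let $\eps\to0$.
\end{proof}

\section{Upper bound for transverse entropy}\label{sec:upper}

\subsection{The cost of a symbol}

By Lemma~\ref{lem:shape}(3), an atom of $\PP_{-l}^0\vee f^l\D_s$ is
close to a single atom of $\xi$. The conditional measure at one of its
points can therefore predict the next symbol at the others.

\begin{lemma}\label{lem:symbol}
For every $\eps>0$ there is an integrable $\psi\ge0$, with
$\int\psi\,dm<h_j+\eps$, that is a cost for adding $\PP$ to
$\PP_{-l}^0\vee f^l\D_s$ for all admissible $(l,s)$ with $l$ large.
\end{lemma}
\begin{proof}
Choose $\eta\in(0,1)$ with $\eta-2\log(1-\eta)<\eps/2$. By
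\eqref{eq:rate} there is $l_0$ such that $\zeta=\xi\vee\PP_{-l_0}^0$
satisfies $H(\PP\mid\zeta)<h_j+\eta$. The theorems of Lusin and Egorov
give a compact set $K$ with
$\int_{M\setminus K}(I(\PP)-\log\eta)\,dm<\eps/2$ on which the
following hold:
\begin{itemize}
\item $m^\zeta_x$ depends only on $\zeta(x)$, $m^\zeta_x(\PP(x))>0$,
and $B^j(x,\rho(x))\subset\xi(x)$;
\item $\rho$ and all the functions $x\mapsto m^\zeta_x(U)$, $U\in\PP$,
are continuous, and $x\mapsto\PP_{-l_0}^1(x)$ is locally constant;
\item for each $T$, the threshold for $l$ in Lemma~\ref{lem:shape}(3)
is uniform.
\end{itemize}
We claim that if $(l,s)$ is admissible, $l$ is large, and $x,y\in K$
lie in the same atom of $\PP_{-l}^0\vee f^l\D_s$, then
\begin{equation}\label{eq:predict}
 m^\zeta_y(\PP(x))\ge(1-\eta)\,m^\zeta_x(\PP(x)).
\end{equation}
Otherwise there are counterexamples with $l\to\infty$ that converge to
a pair $(x,y)\in K^2$. This pair satisfies $r_{-n}\le\rho(x)e^{-an}$
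for all $n\ge0$, so $y\in\xi(x)$. It also satisfies
$y\in\PP_{-l_0}^0(x)$. Hence $m^\zeta_y=m^\zeta_x$. But continuity
gives $m^\zeta_y(\PP(x))\le(1-\eta)m^\zeta_x(\PP(x))$, which
contradicts $m^\zeta_x(\PP(x))>0$.

Define
\[
 e^{-\psi(x)}=\begin{cases}
 (1-\eta)^2\,m^\zeta_x(\PP(x)),&x\in K,\\
 \eta\,m(\PP(x)),&x\notin K.\end{cases}
\]
Then $\int\psi\,dm<h_j+\eps$. Let $A$ be an atom of
$\PP_{-l}^0\vee f^l\D_s$, and pick $y\in A\cap K$. By
\eqref{eq:predict},
\[
 \sum_{U\in\PP}\sup_{A\cap U}e^{-\psi}
 \le\sum_{U\in\PP}\bigl((1-\eta)m^\zeta_y(U)+\eta\,m(U)\bigr)\le1 .
\]
If $A\cap K$ is empty, only the second term is needed.
\end{proof}

\subsection{Itineraries in a small cube}

\begin{theorem}\label{thm:key}
We have
\[
 I(\PP_0^{t/a}\mid\D_t)\lesssim\frac ta\,h_j-I(\D_t\mid\xi).
\]
\end{theorem}

At each scale we divide the position of a point in its cube into two
parts: a slab parallel to $E^{(j)}$, and the position inside that slab.
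The leaf nearly determines the first part. Given the slab, the
itinerary nearly determines the second.

\begin{proof}
Fix $\eps,\alpha>0$ and an integer $N\ge1$, and take $\psi$ from
Lemma~\ref{lem:symbol}. Put $\Q_k=\D_{kN}$ and
$l_k=\lceil kN/a\rceil$. Let $X_\alpha$ be the set where the angle
between $E^{(j)}$ and $E^{\widehat{(j)}}$ exceeds $\alpha$. This
condition is void if one of the bundles is zero.

By Lemma~\ref{lem:shape}, $X_\alpha$ is covered, up to a null set, by
countably many sets $G$ of the following kind. There are an integer
$k_*$ and fixed subspaces $F,F'\subset\R^{n_0}$, at an angle greater
than $\alpha$, such that for $x\in G$ and $k\ge k_*$ the atoms
\[
 (\xi\vee\Q_k)(x)\qquad\text{and}\qquad(\PP_0^{l_k}\vee\Q_k)(x)
\]
lie within $e^{-(k+1)N}$ of $x+F$ and $x+F'$, respectively. To obtain
these sets, make the two bundles nearly constant and the thresholds in
the lemma uniform. Fix one such $G$.

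Cut $F^\perp$ into cubes of side $e^{-(k+1)N}$. Put two atoms of
$\Q_{k+1}$ in the same \emph{slab} if they lie in the same atom of
$\Q_k$ and the centers of their cubes project into the same cube of
$F^\perp$. The slabs form a partition $\Sl_k$ with
$\Q_k\prec\Sl_k\prec\Q_{k+1}$. The projection to $F^\perp$ vanishes on
$F$, and it multiplies lengths in $F'$ by at least $\sin\alpha$. So
there is a constant $C_\alpha$, independent of $N$ and $G$, such that
for $x\in G$ and $k\ge k_*$:
\begin{itemize}
\item $(\xi\vee\Q_k)(x)$ meets at most $C_\alpha$ slabs;
\item $(\PP_0^{l_k}\vee\Sl_k)(x)$ meets at most $C_\alpha$ atoms of
$\Q_{k+1}$.
\end{itemize}

First start from $\xi\vee\Q_{k_*}$. For $k=k_*,\dots,n-1$, add $\Sl_k$
at the cost $\log C_\alpha$, and then $\Q_{k+1}$ at the cost
$I(\Q_{k+1}\mid\Sl_k)$. By Lemma~\ref{lem:cost}, almost everywhere on
$G$,
\begin{equation}\label{eq:code1}
 I(\Q_n\mid\xi)\le\sum_{k_*\le k<n}I(\Q_{k+1}\mid\Sl_k)
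   +n\log C_\alpha+o(n).
\end{equation}

Next start from $\Q_{k_*}\vee\PP_0^{l_{k_*}}$. For each $k$, add
$\Sl_k$ at the cost $I(\Sl_k\mid\Q_k)$, and then $\Q_{k+1}$ at the cost
$\log C_\alpha$. Then add the symbols at the times $l_k\le l<l_{k+1}$.
When the symbol at time $l$ is added, the current partition refines
\[
 \PP_0^l\vee\D_{kN}=f^{-l}(\PP_{-l}^0\vee f^l\D_{kN}).
\]
After increasing $k_*$, the pair $(l,kN)$ is admissible and $l$ is
large. So this symbol costs $\psi\circ f^l$. Almost everywhere on $G$,
we obtain
\begin{equation}\label{eq:code2}
 I(\Q_n\vee\PP_0^{l_n})\le\sum_{k_*\le k<n}I(\Sl_k\mid\Q_k)
   +n\log C_\alpha+l_n(h_j+\eps)+o(n).
\end{equation}

By the chain rule, the sums in \eqref{eq:code1} and \eqref{eq:code2}
add up to $I(\Q_n)-I(\Q_{k_*})$. Add the two inequalities, subtract
$I(\Q_n)$, and take $n=\lfloor t/N\rfloor$. This gives
\[
 I(\D_t\mid\xi)+I(\PP_0^{t/a}\mid\D_t)
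 \le\frac ta(h_j+\eps)+\frac{2t}N\log C_\alpha+o(t)
\]
almost everywhere on $G$, and hence on $X_\alpha$. Let $N\to\infty$ and
$\eps\to0$, and then let $\alpha\to0$, all along sequences.
\end{proof}

\subsection{Longer itineraries}

\begin{proposition}\label{prop:upper}
For $\tau\ge1/a$,
\begin{equation}\label{eq:forward}
 I(\PP_0^{\tau t}\mid\D_t)\lesssim\tau th_j-I(\D_t\mid\xi)
   +t\sum_{k>j}d_k(\tau\lambda_k-1)^+ .
\end{equation}
For $\tau>0$,
\begin{equation}\label{eq:backward}
 I(\D_t\vee\PP_{-\tau t}^{t/a})\lesssim\Bigl(\tau+\frac1a\Bigr)th_j
   +t\sum_{k>j}d_k(\tau\lambda_k+1)^+ .
\end{equation}
\end{proposition}
\begin{proof}
For \eqref{eq:forward} put $\kappa=-1/\tau$ and $J=[0,\tau t]$. For
\eqref{eq:backward} put $\kappa=1/\tau$ and $J=[-\tau t,0]$. Take $N,g$
from Lemma~\ref{lem:cube} for the family in Lemma~\ref{lem:shape}(2),
so that $\chi=\sum_{k>j}d_k(\lambda_k+\kappa)^+$. Take $\psi$ from
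Lemma~\ref{lem:symbol}. Let $k$ run upwards through the multiples of
$N$ in $J$, and put
\[
 s_k=t+\kappa k,\qquad n_k=k+\lceil s_k/a\rceil,\qquad
 \A_k=f^{-k}\D_{s_k}\vee\PP_k^{n_k}.
\]
The sequence $n_k$ is nondecreasing because $1+\kappa/a\ge0$, and its
increments are bounded.

Suppose that the current partition refines $\A_k$ and that $s_k$ is
large. Add $f^{-k-N}\D_{s_{k+N}}$ at the cost $g\circ f^k$. Then add
the symbols at the times $n_k\le n<n_{k+N}$ at the costs
$\psi\circ f^n$. Both steps are allowed, because the pairs $(n-k,s_k)$
with $n_k\le n\le n_{k+N}$ are admissible. The resulting partition
refines $\A_{k+N}$. For the boundedly many $k$ at which $s_k$ is not
large, the same additions cost $o(t)$ in total.

In the first case we start from $\A_0=\D_t\vee\PP_0^{t/a}$, and we
obtain all symbols up to time $\tau t-O(1)$. By Birkhoff's theorem,
\[
 I(\PP_0^{\tau t}\mid\D_t\vee\PP_0^{t/a})
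 \lesssim(\tau-1/a)\,t(h_j+\eps)+\tau t(\chi+\eps).
\]
Add Theorem~\ref{thm:key} and let $\eps\to0$ to get
\eqref{eq:forward}.

In the second case the first $s_k$ is bounded, so the first $\A_k$ can
be added to the trivial partition at the cost $o(t)$. We end with
$\D_t$ and all symbols from time $-\tau t+O(1)$ to time $t/a$. The
total cost is $\lesssim(\tau+1/a)t(h_j+\eps)+\tau t(\chi+\eps)$. This
gives \eqref{eq:backward}.
\end{proof}

\section{Entropy formulas}\label{sec:formulas}

Write $h=h_m(f)$. Fix a point $x$ at which all the asymptotic relations
used below hold, for $f$ and $f^{-1}$ and all rational parameters. Let
a sequence of radii $r\to0$ be given, and put
$t=\lfloor-\log r\rfloor$. Since $\log\#\D_t=O(t)$, we can pass to a
subsequence along which there are finite limits
\[
 I(\D_t)(x)/t\to\delta,\qquad I(\D_t\mid\xi_j)(x)/t\to\delta_j
\]
for all separated $j\le u$, and likewise for $f^{-1}$. By
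\eqref{eq:cubeball}, these are also the limits of $\delta(x,r)$ and
$\delta_j(x,r)$. Inequalities between the limits extend from rational
to real parameters by continuity.

\subsection{Between two separated levels}

\begin{lemma}\label{lem:between}
Let $i<j\le u$ be separated. There are $\gamma_k\in[0,d_k]$,
$i<k\le j$, with $\sum\gamma_k=\delta_j-\delta_i$ and
$\sum\lambda_k\gamma_k=h_j-h_i$.
\end{lemma}
\begin{proof}
The possible values of $(\sum\gamma_k,\sum\lambda_k\gamma_k)$ form a
compact convex set. In terms of its support function, we must show that
\begin{equation}\label{eq:support}
 \sigma(\delta_j-\delta_i)+\tau(h_j-h_i)
 \le\sum_{i<k\le j}d_k(\sigma+\tau\lambda_k)^+
\end{equation}
for all $(\sigma,\tau)\in\R^2$.

Let $1/a_i\le\tau\le1/a_j$. Then $\tau\lambda_k>1$ for $k\le i$, and
$\tau\lambda_k<1$ for $k>j$. By \eqref{eq:mono},
\[
 I(\PP_0^{\tau t}\mid\D_t\vee\xi_i)
 \lesssim I(\PP_0^{\tau t}\mid\D_t\vee\xi_j)
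 \lesssim I(\PP_0^{\tau t}\mid\D_t).
\]
Apply Proposition~\ref{prop:lower} to the first two terms, and
\eqref{eq:forward} at level $i$ to the third. We get
\begin{align*}
 \tau h_i-\delta_i&\le\tau h_j-\delta_j
   +\sum_{i<k\le j}d_k(1-\tau\lambda_k)^+,\\
 \tau h_j-\delta_j&\le\tau h_i-\delta_i
   +\sum_{i<k\le j}d_k(\tau\lambda_k-1)^+.
\end{align*}
So \eqref{eq:support} holds on the cone spanned by $v=(-1,1/a_i)$ and
$w=(-1,1/a_j)$, and on the opposite cone. The rest of the plane is
covered by the cones spanned by $\{-v,w\}$ and by $\{v,-w\}$. On each
of these the right side of \eqref{eq:support} is linear, since
$a_j<\lambda_k<a_i$ for $i<k\le j$. The inequality holds at their
generators, and hence throughout.
\end{proof}

\subsection{The remaining exponents}

Let $j$ be the largest separated level with $j\le u$. Write
$a_+,h_+,\delta_+,\xi_+$ for $a_j,h_j,\delta_j,\xi_j$. Write
$a_-,h_-,\delta_-$ for the corresponding quantities of $f^{-1}$. Put
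\[
 \Delta=\delta-\delta_+-\delta_-,\qquad g_\pm=h-h_\pm\ge0 .
\]
In this subsection all sums run over the set of $k$ with
$-a_-<\lambda_k<a_+$, which may be empty.

\begin{lemma}\label{lem:central-ineq}
For all real $p,q,\tau$,
\begin{align}
 pg_++qg_--\Delta&\le\sum d_k(p\lambda_k^++q\lambda_k^--1)^+,
 \label{eq:c1}\\
 \Delta+\tau(g_+-g_-)&\le\sum d_k(1+\tau\lambda_k)^+.\label{eq:c2}
\end{align}
\end{lemma}
\begin{proof}
Raising $p$ to $1/a_+$, or $q$ to $1/a_-$, does not change the right
side of \eqref{eq:c1} and does not decrease the left side. So assume
$p\ge1/a_+$ and $q\ge1/a_-$. Since $\PP$ generates, Birkhoff's theorem,
the chain rule, and \eqref{eq:mono} give
\begin{align*}
 (p+q)th&\approx I(\PP_{-qt}^0\mid\PP_0^\infty)
   +I(\PP_0^{pt}\mid\PP_{-\infty}^0)\lesssim I(\PP_{-qt}^{pt})\\
 &\lesssim I(\D_t)+I(\PP_0^{pt}\mid\D_t)+I(\PP_{-qt}^0\mid\D_t).
\end{align*}
Bound the last two terms by \eqref{eq:forward} for $f$ and $f^{-1}$.
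This gives \eqref{eq:c1}.

Now let $\tau\ge1/a_-$. The chain rule gives
\[
 I(\D_t\vee\PP_{-\tau t}^{t/a_+})=I(\D_t)+I(\PP_{-\tau t}^0\mid\D_t)
   +I(\PP_0^{t/a_+}\mid\D_t\vee\PP_{-\tau t}^0).
\]
In the last term, condition also on $\xi_+$, and then remove
$\PP_{-\tau t}^0$ from the conditioning by \eqref{eq:zero} and
\eqref{eq:negl}. This shows that the term is
$\gtrsim I(\PP_0^{t/a_+}\mid\D_t\vee\xi_+)$. We can now apply
\eqref{eq:mono} and the lower bound in Proposition~\ref{prop:lower},
for $f^{-1}$ and for $f$, to the last two terms. Comparing with
\eqref{eq:backward}, we obtain
\[
 \delta+(\tau h_--\delta_-)+\Bigl(\frac{h_+}{a_+}-\delta_+\Bigr)
 \le\Bigl(\tau+\frac1{a_+}\Bigr)h_++\sum d_k(1+\tau\lambda_k)^+ .
\]
The exponents below $-a_-$ contribute nothing to \eqref{eq:backward},
since $\tau\ge1/a_-$. As $h_--h_+=g_+-g_-$, this is \eqref{eq:c2}. The
same argument for $f^{-1}$ gives \eqref{eq:c2} for $\tau\le-1/a_+$. On
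$[-1/a_+,1/a_-]$ both sides are affine in $\tau$, so it holds there
too.
\end{proof}

\begin{lemma}\label{lem:central}
There are $\gamma_k\in[0,d_k]$, for $-a_-<\lambda_k<a_+$, and a number
$z\ge0$ such that
\[
 \sum\gamma_k=\Delta,\qquad \sum\lambda_k^+\gamma_k=g_++z,\qquad
 \sum\lambda_k^-\gamma_k=g_-+z .
\]
\end{lemma}
\begin{proof}
Otherwise the ray $\{(\Delta,g_++z,g_-+z):z\ge0\}$ can be strictly
separated from the compact convex set of all
$\sum\gamma_k(1,\lambda_k^+,\lambda_k^-)$. This gives $(\sigma,p,q)$
with $p+q\ge0$ and
\begin{equation}\label{eq:violate}
 \sigma\Delta+pg_++qg_->\sum d_k(\sigma+p\lambda_k^++q\lambda_k^-)^+ .
\end{equation}
After perturbing $\sigma$ and rescaling, we may assume $\sigma=\pm1$.
The case $\sigma=-1$ contradicts \eqref{eq:c1}.

Let $\sigma=1$. Sending $p$ or $q$ to infinity in \eqref{eq:c1} shows
that $g_\pm\le\sum d_k\lambda_k^\pm$. Let $\tau$ be the point of
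$[-q,p]$ nearest to zero, and put $p'=p-\tau\ge0$ and $q'=q+\tau\ge0$.
If $p'>0$ then $\tau\ge0$, and if $q'>0$ then $\tau\le0$. Hence the
right side of \eqref{eq:violate} equals
\[
 \sum d_k(1+\tau\lambda_k)^++p'\sum d_k\lambda_k^+
   +q'\sum d_k\lambda_k^- .
\]
The left side equals $\Delta+\tau(g_+-g_-)+p'g_++q'g_-$. This
contradicts \eqref{eq:c2} and the bounds on $g_\pm$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Lemma~\ref{lem:between} to each pair of consecutive separated
levels in $\{0,\dots,u\}$, and do the same for $f^{-1}$. Level $0$ is
separated, with $h_0=\delta_0=0$, so summation gives (3) and (4).
Lemma~\ref{lem:central} supplies the remaining $\gamma_k$. Summing over
the whole spectrum, we get
\[
 \sum_k\gamma_k=\delta_++\Delta+\delta_-=\delta,\qquad
 \sum_k\lambda_k^\pm\gamma_k=h_\pm+g_\pm+z=h+z .
\]
These are (1) and (2).
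\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:unstable},
and~\ref{thm:full}]
Suppose that the levels $i-1$ and $i$ are separated. By
Theorem~\ref{thm:general}(3), every sequence of radii has a subsequence
along which $\delta_i(x,r)-\delta_{i-1}(x,r)$ tends to a number
$\gamma_i\in[0,d_i]$ with $\lambda_i\gamma_i=h_i-h_{i-1}$. This number
does not depend on the subsequence, which proves
Theorem~\ref{thm:main}.

If level $j$ is separated, then (2) and (3) give
$h-h_j\le\sum_{k>j}\lambda_k^+\gamma_k$. Lemma~\ref{lem:xi} gives
$h_j\le h$. This proves Theorem~\ref{thm:unstable}.
Theorem~\ref{thm:full} follows by summing Theorem~\ref{thm:main} over
the levels and using $h=h_u$. In all three theorems, the existence of
unstable manifolds implies separation by
Proposition~\ref{prop:exist}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Subtract from $\delta(x,r)$ the quantity $\delta_u(x,r)$ and its
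analogue for $f^{-1}$. By (1), (3), and (4) of
Theorem~\ref{thm:general}, every limit point of the difference is a
number $\gamma_k$ attached to the zero exponent, or is zero if there is
no such exponent. So it lies in $[0,\dim E^c]$. This is the first
assertion. The others follow from Theorem~\ref{thm:full} for $f$ and
$f^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flag}]
Let $D^l(x)$ be the closed intrinsic ball of a small fixed radius about
$x$ in the leaf of $\mathcal F^l$. On these balls the intrinsic and
ambient distances are uniformly comparable. Hence they form plaque
families with a constant radius of invariance, and these families form
a flag. Each quotient $F^l/F^{l-1}$ is one-dimensional and so carries a
single exponent. Proposition~\ref{prop:flag} therefore applies at every
level, and Theorems~\ref{thm:full} and~\ref{thm:product} give the
conclusions.
\end{proof}

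\end{document}
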